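\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}[1]{\frac{d#1}{(2\pi)^d}}

\title[Semiclassical limit of cubic NLS for mixed states]{Semiclassical limit of cubic NLS for mixed states:\\ low regularity, rates and long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Han-Kwan and Rousset derived a singular Vlasov equation from the cubic Schr\"odinger equation for mixed states, on a short time interval, for very smooth data satisfying a quantum Penrose condition. We prove that the limit holds for as long as the Vlasov solution stays regular and stable. Only $s>(d+3)/2$ derivatives are required, none is lost, and the error is of order $\eps^2$ when $s>(d+5)/2$. In dimension $d\ge2$, for small data and for large rapidly expanding data, the solutions are global and scatter, and the convergence is uniform in time up to $t=+\infty$.
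\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hartree, Wigner and singular Vlasov equations}
We consider the limit $\eps\to0$ in the equation
\[
i\eps\partial_t\gamma=\Big[-\frac{\eps^2}{2}\Delta+\widehat V(\eps D)\rho_\gamma,\gamma\Big],\qquad \rho_\gamma(t,x)=\gamma(t,x,x),\quad D=-i\nabla,
\]
for a self-adjoint operator $\gamma(t)$ on $L^2(\R^d)$. Throughout, \emph{$\widehat V$ is real, even, bounded and continuous}. The cases $\widehat V=\pm1$ are the defocusing and focusing cubic equations. The Wigner transform of $\gamma$ is a real function $f_\eps(t,x,v)$ which solves
\begin{equation}\label{W}
\partial_tf_\eps+v\cdot\nabla_xf_\eps+B_\eps[\widehat V(\eps D)\rho_{f_\eps},f_\eps]=0,\qquad f_\eps|_{t=0}=f^0_\eps,
\end{equation}
where $\rho_f=\int f\,dv$ and
\begin{equation}\label{B}
B_\eps[\Phi,f]=\frac i\eps\Big(\Phi\big(x-\tfrac\eps2D_v\big)-\Phi\big(x+\tfrac\eps2D_v\big)\Big)f .
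\end{equation}
The formal limit is
\begin{equation}\label{V}
\partial_tf+v\cdot\nabla_xf-\widehat V(0)\nabla_x\rho_f\cdot\nabla_vf=0,
\end{equation}
called the Vlasov--Benney equation when $\widehat V(0)>0$. Its force is one derivative less regular than the density, and without a stability assumption it is ill-posed in Sobolev spaces \cite{BN,HKN}.

\subsection{Previous results}\mbox{}

\noindent{\bf Potentials independent of $\eps$.} Weak convergence to the Vlasov equation is proved in \cite{LP}, and quantitative results for Coulomb potentials in \cite{LS}. Convergence uniformly in time was recently obtained in dimension three by Hadama and Hong \cite{HH}, with rate $\eps^2$, for small data and potentials $\pm|x|^{-\alpha}$, $1<\alpha<5/3$. Smith \cite{Sm} obtained it near stable homogeneous states, for screened interactions. In these works the force is at least as regular as the density, so \eqref{V} is not covered.

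\smallskip
\noindent{\bf The cubic equation.} Pure WKB states are treated in \cite{Ge,Gr} and analytic mixed states in \cite{BB}. The closest work to ours, and the best result we know for Sobolev mixed states, is the main theorem of Han-Kwan and Rousset \cite{HKR}. It builds on their study of the quasineutral limit \cite{HKR16} and on a work with Chaub for Schwartz potentials. They take $\widehat V\in C_b^\infty$ and quantum Penrose stable data with $m$ derivatives and with weights of order $r$ in $x$ and $v$, where
\[
r\ge2d+2\lfloor d/2\rfloor+8,\qquad m\ge\min(10d+d/2+14+r,\,3d+6+2r).
\]
On a short time interval, they bound $m-1$ derivatives of $f_\eps$ in $L^\infty_t$ and $m$ derivatives of $\rho_{f_\eps}$ in $L^2_t$. Convergence follows by compactness, without a rate.

The paper \cite{HKR} also announces a work with Carrapatoso on local well-posedness of \eqref{V} under the classical Penrose condition. We have not seen it, and claim no priority for the local theory of \eqref{V} itself.

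\subsection{Main results}
Fix a real number $s$ and an integer $r$ such that
\[
s>\frac{d+3}{2},\qquad r>\frac d2 .
\]
Let $P_\pm=v\pm\frac\eps2D_x$. Up to constant factors, these are the vector fields $V_\pm$ of \cite{HKR}. For $\sigma\ge0$ we set
\begin{gather*}
\|f\|_{X^\sigma_\eps}^2=\sum_{|\alpha|,|\beta|\le r}\|P_+^\alpha P_-^\beta f\|_{H^\sigma(\R^{2d})}^2,\qquad
\|f\|_{\HH^\sigma_n}^2=\sum_{|\alpha|\le n}\|v^\alpha f\|^2_{H^\sigma(\R^{2d})},\\
\|\rho\|_{H^\sigma_\eps}=\|\jb{\eps D}^r\rho\|_{H^\sigma(\R^d)},\qquad
\NN_\sigma(f;I)=\sup_{t\in I}\|f(t)\|_{X_\eps^\sigma}+\|\rho_f\|_{L^2(I;H_\eps^{\sigma+1/2})}.
\end{gather*}
We also use the projector $\Pi_\eps=\one_{|\eps D_x|\le1}$.

\begin{definition}
For a bounded function $w$ on $\R^d$, let
\[
\mathcal P_w(x,\zeta,\xi;f)=-2w(\xi)\int_0^\infty e^{-\zeta\tau}\sin\Big(\frac{\tau|\xi|^2}2\Big)\mathcal F_vf(x,\tau\xi)\,d\tau,\qquad
\m_w(f)=\inf_{\substack{x,\xi\in\R^d\\ \operatorname{Re}\zeta>0}}|1-\mathcal P_w| .
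\]
We write $\m=\m_{\widehat V}$. A real solution of \eqref{V} on $[0,T]$ is \emph{regular} if
\[
f\in C([0,T];L^2)\cap L^\infty(0,T;\HH^s_{2r}),\qquad\rho_f\in L^2(0,T;H^{s+1/2}),
\]
and \emph{stable} if $\inf_{[0,T]}\m(f(t))>0$.
\end{definition}

The inequality $\m(f)\ge c_0$ is exactly the $c_0$ quantum Penrose condition of \cite{HKR}.

\begin{thm}\label{main}
Let $d\ge1$, and let $(f_\eps^0)_{\eps\in(0,1]}$ be real data such that
\[
{\bf A1.}\quad\sup_\eps\|f^0_\eps\|_{X_\eps^s}\le M_0,\qquad\qquad{\bf A2.}\quad\inf_\eps\m(f_\eps^0)\ge c_0>0.
\]

\noindent{\rm(i)} {\bf Uniform bounds without loss.} There are $T_0,C>0$ such that, for every $\eps\in(0,1]$, \eqref{W} has a unique solution $f_\eps\in C([0,T_0];X^s_\eps)$, and $\NN_s(f_\eps;[0,T_0])\le C$.

\smallskip
\noindent{\rm(ii)} {\bf Convergence up to the maximal time.} Suppose that $f_\eps^0\to f^0$ in $L^2$. Then \eqref{V} has a unique maximal solution $f$ with datum $f^0$, on an interval $[0,T^*)$, which is regular and stable on compact subintervals. If $T^*<\infty$, then
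\begin{equation}\label{blow}
\inf_{t<T^*}\m(f(t))=0\qquad\text{or}\qquad\|\rho_f\|_{L^2(0,T^*;H^\nu)}=\infty\ \text{ for all }\nu>\tfrac d2+2 .
\end{equation}
For every $T<T^*$ and all small $\eps$, $f_\eps$ exists on $[0,T]$ and $\NN_s(f_\eps;[0,T])\le C_T$. For all $0\le s'<s$,
\begin{equation}\label{conv}
\sup_{[0,T]}\|f_\eps-f\|_{\HH^{s'}_r}+\|\rho_{f_\eps}-\rho_f\|_{L^2(0,T;H^{s'+1/2})}\longrightarrow0 .
\end{equation}

\noindent{\rm(iii)} {\bf Rate.} Suppose moreover that
\begin{equation}\label{theta}
0<\theta\le2,\qquad\theta<s-\frac{d+1}2,\qquad|\widehat V(\xi)-\widehat V(0)|\le C|\xi|^\theta,
\end{equation}
and let $\sigma=s-1-\theta$. Then, for $T<T^*$ and small $\eps$,
\begin{equation}\label{rate}
\sup_{[0,T]}\|f_\eps-f\|_{\HH^\sigma_r}+\|\rho_{f_\eps}-\rho_f\|_{L^2(0,T;H^{\sigma+1/2})}\le C_T\big(\eps^\theta+\|\Pi_\eps(f^0_\eps-f^0)\|_{\HH^\sigma_{2r}}\big).
\end{equation}
\end{thm}

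For the global result, we write $f^\#(t,x,v)=f(t,x+tv,v)$ and $w_\lambda(\xi)=\lambda^{d-2}\widehat V(\lambda\xi)$.

\begin{thm}\label{global}
Let $d\ge2$ and $a>0$. Assume that the real functions $g_\eps^0(x,v)=f^0_\eps(x,v+ax)$ satisfy {\bf A1}, and that one of the following holds:
\begin{itemize}
\item[(a)] $a=1$, and $M_0$ is small enough in terms of $d,s,r,V$;
\item[(b)] $\m_{w_\lambda}(g^0_\eps)\ge c_0>0$ for all $\eps$ and all $\lambda\in[0,1]$, and $a$ is large enough in terms of $d,s,r,V,M_0,c_0$.
\end{itemize}
Then for every $\eps\in(0,1]$, \eqref{W} has a global solution with $f_\eps^\#\in C([0,+\infty];H^s)$. Uniformly in $\eps$ and $t\ge0$,
\begin{equation}\label{decay}
\|f_\eps^\#(t)\|_{H^s}+\jb t^d\|\rho_{f_\eps}(t)\|_{L^\infty}+\jb t^{d-1}\|f_\eps^\#(t)-f_\eps^\#(+\infty)\|_{L^2}\le C.
\end{equation}
If $f^0_\eps\to f^0$ in $L^2$, then \eqref{V} has a global solution $f$ with datum $f^0$ which satisfies \eqref{decay}, and $f_\eps^\#\to f^\#$ in $C([0,+\infty];H^{s'})$ for all $s'<s$. Under \eqref{theta}, with $\sigma=s-1-\theta$ and $g^0(x,v)=f^0(x,v+ax)$,
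\[
\sup_{0\le t\le+\infty}\|f^\#_\eps(t)-f^\#(t)\|_{H^\sigma}\le C\big(\eps^\theta+\|\Pi_\eps(g^0_\eps-g^0)\|_{\HH^\sigma_{2r}}\big).
\]
\end{thm}

Some comments are in order.
\begin{itemize}
\item The assumptions of \cite{HKR} imply {\bf A1}, {\bf A2} and \eqref{theta}, with $s=m$ and $\theta=2$. For $d=3$, their conditions $m\ge47$, $r\ge16$ become $s>3$, $r\ge2$. No weight in $x$ is needed in Theorem \ref{main}. If such weights are present, our bound on the density allows them to be propagated by the energy estimate of \cite[Section 3.3]{HKR}.
\item For the cubic equation, $\theta=1$ is always admissible, and $\theta=2$ is admissible when $s>(d+5)/2$. This is the order of the first correction in the Taylor expansion of \eqref{B}.
\item Case (a) covers both signs of the interaction. Case (b) has no size restriction. For $\widehat V=1$, it applies to the stable local Maxwellians listed in \cite[Section 1.6]{HKR}, once their mean velocity $u(x)$ is replaced by $u(x)+ax$.
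\item The condition $s>(d+3)/2$ is the one under which $\rho\in H^{s+1/2}$ gives a Lipschitz force. We do not prove that it is optimal, and we make no claim beyond $T^*$.
\end{itemize}

\subsection{Notations}
We write $\widehat f(k,\eta)=\iint e^{-i(k\cdot x+\eta\cdot v)}f\,dx\,dv$, so that $\widehat{\rho_f}(k)=\widehat f(k,0)$. Sobolev norms are computed on the Fourier side, and $\|\cdot\|$ is the $L^2$ norm. Set
\[
\Lambda(k,\eta)=(1+|k|^2+|\eta|^2)^{1/2},\qquad\Q f=\big(\mathcal F(P_+^\alpha P_-^\beta f)\big)_{|\alpha|,|\beta|\le r}.
\]
We abbreviate $\|f\|_\sigma=\|f\|_{X^\sigma_\eps}=\|\Lambda^\sigma\Q f\|$, $|\rho|_\sigma=\|\rho\|_{H^\sigma_\eps}$ and $B=B_\eps$. We fix any $s_0\in(\frac{d+3}2,s)$, and then $\delta>0$ such that
\[
\nu_0:=s_0-\tfrac32-3\delta>\tfrac d2 .
\]
For functions of $(k,\eta)$ we use the dual pair of norms
\[
\|W\|_+=\|\jb\eta^{-\frac12-\delta}\Lambda^{\frac12}W\|,\qquad\|G\|_-=\|\jb\eta^{\frac12+\delta}\Lambda^{-\frac12}G\|.
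\]
Their $L^2$ norms in time are denoted by $\|\cdot\|_{L^2_\pm}$. Constants never depend on $\eps$. They may depend on $d,r,V$ and on the Sobolev exponents.

\section{Strategy and organization of the paper}

As in \cite{HKR16,HKR}, the main task is to estimate the density, by combining an averaging effect with the Penrose condition. The weights $P_\pm$, their commutation properties and the trace bound \eqref{tr1} are taken from \cite{HKR}. There, the averaging effect comes from a Fourier integral parametrix, which consumes many derivatives. We do not use a parametrix.

\smallskip
\noindent$\bullet$ {\bf Two positive commutators.} In Fourier variables, free transport is the motion $\dot\eta=-k$, and the density is the trace at $\eta=0$. A bounded multiplier which is monotone along this motion yields the half derivative of \cite{GLPS}. This way of proving averaging lemmas is due to Jabin, Lin and Tadmor \cite{JLT} and to Ars\'enio and Lerner \cite{AL}. It parallels local smoothing for Schr\"odinger equations \cite{KPV,Doi}. We use two multipliers whose commutators with $B_\eps$ are bounded uniformly in $\eps$ by two derivatives of the potential. The first controls the solution by its density. The second shows that little reaches $\eta=0$ from the region $|\eta|\ge R$ when $R$ is large.

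\smallskip
\noindent$\bullet$ {\bf Penrose stability.} For $|\eta|\lesssim R$, transport by the force is of lower order. The density therefore solves a Volterra equation up to small errors. We invert it by freezing the frequency. This gives one estimate, Proposition \ref{stab}, which provides both a tame a priori bound and the error bound.

\smallskip
\noindent$\bullet$ {\bf Infinite times.} The pseudo-conformal transformation maps $[0,+\infty)$ to a bounded interval, and the new coupling is bounded if $d\ge2$. It was used for NLS with quadratically oscillating data in \cite{CW}, which is the model for case (b), and for Vlasov--Poisson in \cite{FOPW}.

\smallskip
Section \ref{s3} contains trace and bilinear estimates, Section \ref{s4} the averaging lemmas, and Section \ref{s5} the estimate of the density. The theorems are proved in Section \ref{s6}.

\section{Preliminaries for the Wigner equation}\label{s3}

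\subsection{A time-dependent coupling}
To treat both theorems together, we study
\begin{equation}\label{Wa}
\partial_tf+v\cdot\nabla_xf+B[\Phi_f,f]=0,\qquad\Phi_f=w(t,\eps D)\rho_f,\quad w(t,\cdot)=w_{1-at}.
\end{equation}
Either $a=0$, which is \eqref{W}, or $a>0$, $d\ge2$ and all times lie in $[0,1/a]$. In the second case, $\m$ stands for $\inf_{\lambda\in[0,1]}\m_{w_\lambda}$. The \emph{limit equation} is \eqref{V} with $w(t,0)$ in place of $\widehat V(0)$. Until Section \ref{s6g}, \emph{constants do not depend on $a$ or on the initial time}, which we translate to $0$ when convenient.

The function $(\lambda,\xi)\mapsto w_\lambda(\xi)$ is bounded, and uniformly continuous on compact sets. Hence, uniformly in $a$,
\begin{equation}\label{wc}
\sup\Big\{\frac{|w(t',\xi')-w(t,\xi)|}{\jb\xi}:\ a|t'-t|\le\kappa,\ |\xi'-\xi|\le\kappa|\xi|\Big\}\xrightarrow[\kappa\to0]{}0 .
\end{equation}

\subsection{Trace inequalities}
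The operators $P_\pm$ commute with each other, with $v\cdot\nabla_x$ and with functions of $D_x$. Since $v=\frac12(P_++P_-)=P_\pm\mp\frac\eps2D_x$,
\begin{equation}\label{comp}
\|f\|_{\HH^\sigma_r}\lesssim\|f\|_\sigma,\qquad\text{and}\qquad\|f\|_\sigma\simeq\|f\|_{\HH^\sigma_{2r}}\ \text{ if }\ \operatorname{supp}\widehat f\subset\{\eps|k|\le2\}.
\end{equation}
As $r\ge\frac{d+1}2$, the Sobolev inequalities in $\eta$ give, with $\kappa_0=1-\frac d{2r}>0$,
\begin{equation}\label{GN}
\|\widehat f\|_{L^2_kL^\infty_\eta}\lesssim\|f\|^{\kappa_0}\|f\|_{\HH^0_r}^{1-\kappa_0},\qquad\|\widehat f\|_{L^2_kC^{1/4}_\eta}\lesssim\|f\|_{\HH^0_r}.
\end{equation}
For $|\omega|=1$ and $z\in\R$, consider the disc $\Sigma(z,\omega)=\{z\omega+y:\ y\perp\omega,\ |y|\le1\}$. It is a point if $d=1$. For a function $W(k,\eta)$ we set
\[
W^\flat(k,z)=\|W(k,\cdot)\|_{L^2(\Sigma(z,k/|k|))},\qquad\text{so that}\quad\|W^\flat(k,\cdot)\|_{L^2_z}\le\|W(k,\cdot)\|_{L^2_\eta}.
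\]

\begin{lem}
For $\sigma\ge0$ we have
\begin{align}
|\rho_f|_\sigma&\lesssim\|f\|_\sigma,\label{tr1}\\
\jb{\eps k}^r\,|\widehat f(k,zk/|k|)|&\lesssim(\Q f)^\flat(k,z)\quad\text{for a.e. }(k,z),\label{tr2}\\
\sup_{|\omega|=1}\int_0^\infty\!\!\int\Lambda(k,z\omega)^{1+\delta}|\widehat f(k,z\omega)|\,dk\,dz&\lesssim\|f\|_{\HH^{s_0}_r}.\label{tr3}
\end{align}
\end{lem}

\begin{proof}
For \eqref{tr1}, take the Fourier transform in $x$, apply Cauchy--Schwarz in $v$, and use
$\int\jb{v+\frac{\eps k}2}^{-2r}\jb{v-\frac{\eps k}2}^{-2r}dv\lesssim\jb{\eps k}^{-2r}$.

By Sobolev embedding, $|\widehat f(k,z\omega)|\lesssim\|\widehat f(k,\cdot)\|_{H^r(\Sigma(z,\omega))}$. On this disc $\Lambda(k,\eta)\ge\Lambda(k,z\omega)$. Cauchy--Schwarz in $(k,z)$ then gives \eqref{tr3}, because $s_0-1-\delta>\frac{d+1}2$.

Now let $\omega=k/|k|$. On the Fourier side $P_\pm=i\nabla_\eta\pm\frac\eps2k$, so
\[
\eps|k|=\omega\cdot P_+-\omega\cdot P_-,\qquad ie\cdot\nabla_\eta=e\cdot P_+=e\cdot P_-\quad\text{for }e\perp\omega .
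\]
Each term in the expansion of $(\eps|k|)^r$ has $j$ factors $P_+$ and $r-j$ factors $P_-$, for some $j$. A derivative of order at most $r$ along the disc can be written with at most $r-j$ factors $P_+$ and at most $j$ factors $P_-$. Thus $\jb{\eps k}^r\|\widehat f(k,\cdot)\|_{H^r(\Sigma(z,\omega))}\lesssim(\Q f)^\flat(k,z)$, which proves \eqref{tr2}.
\end{proof}

\begin{lem}\label{margin}
We have $\m(f)\ge1-C\|f\|_{\HH^{s_0}_r}$. On bounded subsets of $\HH_r^{s_0}$, $\m$ is uniformly continuous for the $L^2$ distance.
\end{lem}

\begin{proof}
The function $\mathcal P_{w_\lambda}$ is linear in $f$. Since $|\sin y|\le|y|$, for every $R\ge1$,
\[
|\mathcal P_{w_\lambda}|\lesssim\sup_{|\omega|=1}\int_0^\infty\!\!\int z|\widehat f(k,z\omega)|\,dk\,dz\lesssim R^{-\delta}\|f\|_{\HH^{s_0}_r}+C_R\|f\|^{\kappa_0}\|f\|_{\HH^0_r}^{1-\kappa_0}.
\]
We used \eqref{tr3} where $\Lambda\ge R$, and \eqref{GN} elsewhere. Both claims follow.
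\end{proof}

\subsection{Bilinear estimates}
Let $S_\eps(y)=\frac2\eps\sin\frac{\eps y}2$. Then $\widehat{B[\Psi,h]}=\mathcal B_\Psi\widehat h$, where
\[
\mathcal B_\Psi W(k,\eta)=\int S_\eps(\ell\cdot\eta)\widehat\Psi(\ell)W(k-\ell,\eta)\dd\ell .
\]
For real $\Psi$, this operator is skew-adjoint. In such integrals we write $p=k-\ell$ and $\Lambda'=\Lambda(p,\eta)$. The inequalities of Young and Cauchy--Schwarz give, for $\nu>d/2$,
\begin{equation}\label{young}
\Big\|\int\big(\jb\ell^{-\nu}+\Lambda'^{-\nu}\big)|U(\ell)|\,|W(k-\ell,\eta)|\,d\ell\Big\|\lesssim\|U\|\,\|W\| .
\end{equation}
Given $\sigma\ge0$, define
\[
\K_j[\Psi,h](k,\eta)=\int n_j\,\jb{\eps\ell}^r|\widehat\Psi(\ell)|\,|\Q h(k-\ell,\eta)|\,d\ell,\qquad j=1,2,3,
\]
where
\[
n_1=\one_{\jb\ell\le2\Lambda'}\jb\ell^2\Lambda'^\sigma,\qquad n_2=\one_{\jb\ell\le2\Lambda'}\jb\ell\Lambda'^{\sigma+1},\qquad n_3=\one_{\jb\ell>2\Lambda'}\jb\ell^{\sigma+1}\Lambda' .
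\]

\begin{lem}\label{bil}
Let $\sigma\ge0$ and $s_1=\max(s_0,\sigma+1)$. Pointwise in $(k,\eta)$,
\begin{equation}\label{pw}
|\Lambda^\sigma\Q B[\Psi,h]-\mathcal B_\Psi\Lambda^\sigma\Q h|\lesssim\K_1+\K_3,\qquad|\Lambda^\sigma\Q B[\Psi,h]|\lesssim\K_2+\K_3 .
\end{equation}
Moreover,
\begin{equation}\label{Kj}
\begin{aligned}
\|\K_1\|&\lesssim|\Psi|_{s_0+\frac12}\|h\|_\sigma,&\|\K_2\|&\lesssim|\Psi|_{\sigma+\frac12}\|h\|_{s_1},\\
\|\K_3\|&\lesssim|\Psi|_{s_1+\frac12}\|h\|_\sigma,\qquad&\|\jb\eta^\delta\K_3\|_-&\lesssim|\Psi|_{\sigma+\frac12}\|h\|_{s_0-\delta}.
\end{aligned}
\end{equation}
If $\sigma>d/2$, then also
\begin{equation}\label{crude}
\|B[\Psi,h]\|_\sigma\lesssim\eps^{-1}|\Psi|_\sigma\|h\|_\sigma .
\end{equation}
\end{lem}

\begin{proof}
Write $\mathcal B_\Psi=\frac1{i\eps}(M_+[\Psi]-M_-[\Psi])$, where $M_\pm$ has $e^{\pm i\eps\ell\cdot\eta/2}$ in place of $S_\eps(\ell\cdot\eta)$. Direct computation gives $[P_\pm,M_\pm[\Psi]]=0$ and $[P_\pm,M_\mp[\Psi]]=\pm M_\mp[\eps D\Psi]$. By iteration,
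\begin{equation}\label{wcomm}
|\Q B[\Psi,h]-\mathcal B_\Psi\Q h|\lesssim\int|\ell|\jb{\eps\ell}^{r-1}|\widehat\Psi(\ell)|\,|\Q h(k-\ell,\eta)|\,d\ell .
\end{equation}
We have $|S_\eps(\ell\cdot\eta)|\le|\ell|\Lambda'$. If $\jb\ell\le2\Lambda'$, then $\Lambda\lesssim\Lambda'$ and $|\Lambda^\sigma-\Lambda'^\sigma|\lesssim\jb\ell\Lambda'^{\sigma-1}$. Otherwise $\Lambda\simeq\jb\ell$. This proves \eqref{pw}.

The bounds \eqref{Kj} follow from \eqref{young} and the inequalities
\begin{align*}
n_1&\lesssim\jb\ell^{s_0+\frac12-\nu_0}\Lambda'^\sigma,&n_2&\lesssim\jb\ell^{\sigma+\frac12-\nu_0}\Lambda'^{s_1},\\
n_3&\lesssim\jb\ell^{s_1+\frac12}\Lambda'^{\sigma-\nu_0},&\jb\eta^{\frac12+2\delta}\Lambda^{-\frac12}n_3&\lesssim\jb\ell^{\sigma+\frac12}\Lambda'^{s_0-\delta-\nu_0}.
\end{align*}
For \eqref{crude}, combine \eqref{wcomm} and \eqref{young} with $|S_\eps|\le2/\eps$, $|\ell|\le\jb{\eps\ell}/\eps$ and $\Lambda^\sigma\lesssim\jb\ell^\sigma+\Lambda'^\sigma$.
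\end{proof}

Free transport is a strongly continuous group on $X^\sigma_\eps$. By \eqref{tr1}, \eqref{crude} and Picard iteration, \eqref{Wa} has, for fixed $\eps$, a unique maximal solution continuous in $X_\eps^s$. It continues as long as its norm stays bounded. For real data it is real and its $L^2$ norm is conserved. Finally, $|S_\eps(y)|\le|y|$ gives the uniform bounds
\begin{equation}\label{lip}
\|B[\Phi_f,f]\|\lesssim\|w(t,\cdot)\|_{L^\infty}\|f\|_{\HH^{s_0}_r}^2,\qquad\|\partial_tf\|\lesssim\|f\|_{\HH^{s_0}_r}+\|f\|^2_{\HH^{s_0}_r}.
\end{equation}
They hold for the limit equation as well.

\section{Quantum averaging lemmas}\label{s4}

From now on $R>2\sqrt d$. We introduce the incoming region
\[
\Gamma_R=\{(k,\eta):\ |k|\ge R,\ \eta\in\Sigma(z,k/|k|)\text{ for some }z\in[R,2R]\}.
\]

\subsection{Smoothing and incoming estimates}

\begin{prop}\label{smooth}
Let $\Phi$ be real, with $\beta:=\int_0^T(1+|\Phi|_{s_0+1/2})\,dt\le1$. Let $W\in C([0,T];L^2)$ solve
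\begin{equation}\label{eqW}
(\partial_t-k\cdot\nabla_\eta)W+\mathcal B_\Phi W=Z,\qquad Z\in L^1(0,T;L^2),
\end{equation}
where $|Z|\le E+G$ with $E,G\ge0$. Then $Y:=\|W\|_{L^\infty L^2}+\|W\|_{L^2_+}$ is finite and, uniformly in $R$,
\begin{gather}
Y\lesssim\|W(0)\|+\|E\|_{L^1L^2}+\|G\|_{L^2_-},\label{sm1}\\
\frac1R\int_0^T\!\!\int_{\Gamma_R}|k||W|^2\lesssim\|W(0)\|^2+\beta Y^2+Y\big(\|E\|_{L^1L^2}+R^{-\delta}\|\jb\eta^\delta G\|_{L^2_-}\big).\label{sm2}
\end{gather}
\end{prop}

\begin{proof}
Let $b(k,\eta)$ be real and Lipschitz in $\eta$, with
\begin{equation}\label{adm}
|b|\le C,\qquad|b(k,\eta)-b(k',\eta)|\le C\frac{|k-k'|}{\jb\eta},\qquad k\cdot\nabla_\eta b\ge-C.
\end{equation}
The factor $\jb\eta^{-1}$ compensates for the growth of $S_\eps(\ell\cdot\eta)$, so that
\[
\|[b,\mathcal B_\Phi]\|_{L^2\to L^2}\lesssim\int|\ell|^2|\widehat\Phi(\ell)|\,d\ell\lesssim|\Phi|_{s_0+1/2}.
\]
Since $\mathcal B_\Phi$ is skew-adjoint,
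\begin{equation}\label{id}
\Big[\int b|W|^2\Big]_0^t+\int_0^t\!\!\int(k\cdot\nabla_\eta b)|W|^2=\int_0^t\Big(2\operatorname{Re}\jb{bZ,W}-\jb{[b,\mathcal B_\Phi]W,W}\Big).
\end{equation}
To justify this identity, note that $\mathcal B_\Phi W\in L^1L^2$ because $\eps>0$. Hence $W(t,k,\eta-tk)$ is absolutely continuous in $t$ with values in $L^2$. We may differentiate $\int_{|k|\le n}b|W|^2$, integrate in time, and let $n\to\infty$ using the last bound in \eqref{adm}.

\smallskip
\noindent$\bullet$ {\bf Proof of \eqref{sm1}.} Take
\[
b=\Lambda^{-1}\sum_{j=1}^dk_j\int_0^{\eta_j}\jb y^{-1-2\delta}dy .
\]
It satisfies \eqref{adm}. Indeed $|\nabla_k(k_j/\Lambda)|\le2/\Lambda$, and since $\Lambda-|k|^2/\Lambda\le\jb\eta$,
\[
k\cdot\nabla_\eta b=\Lambda^{-1}\sum_jk_j^2\jb{\eta_j}^{-1-2\delta}-\frac{k\cdot\eta}{\Lambda^2}\,b\ge\Lambda\jb\eta^{-1-2\delta}-C .
\]
As $Z\in L^1L^2$, \eqref{id} first shows that $Y<\infty$. Using \eqref{id} with the multiplier $1$ and then with $b$, we get
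$Y^2\lesssim\|W(0)\|^2+Y(\|E\|_{L^1L^2}+\|G\|_{L^2_-})$, which gives \eqref{sm1}.

\smallskip
\noindent$\bullet$ {\bf Proof of \eqref{sm2}.} Let $c_d=1/(2\sqrt d)$ and $\varphi(y)=\min((y-c_d)_+,3)$. Take
\[
b=\Lambda^{-1}\sum_{j=1}^d\big((k_j)_+\varphi(\eta_j/R)+(-k_j)_+\varphi(-\eta_j/R)\big).
\]
This function is nonnegative and vanishes for $|\eta|\le c_dR$. It satisfies \eqref{adm} uniformly in $R$, with
\[
k\cdot\nabla_\eta b\ge\frac1{R\Lambda}\sum_jk_j^2\,\varphi'\big(\operatorname{sgn}(k_j)\eta_j/R\big)-C .
\]
At a point of $\Gamma_R$, choose $j$ with $|k_j|\ge|k|/\sqrt d$. Then $\operatorname{sgn}(k_j)\eta_j\in[R/\sqrt d-1,2R+1]$, so $\varphi'=1$ in the $j$th term. Also $\Lambda\lesssim|k|$ on $\Gamma_R$. Therefore $k\cdot\nabla_\eta b\ge C^{-1}R^{-1}|k|\one_{\Gamma_R}-C$ almost everywhere. In \eqref{id} we drop the nonnegative term at time $T$ and use $\|bG\|_-\lesssim R^{-\delta}\|\jb\eta^\delta G\|_-$. This gives \eqref{sm2}.
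\end{proof}

\subsection{Averages along free characteristics}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\sigma\ge0$, set
\[
\mu(k)=\jb k^{\sigma+\frac12}\jb{\eps k}^r,\qquad\mathcal I_RN(t,k)=\int_0^t\chi(\tau|k|/R)\,\widehat N(t-\tau,k,\tau k)\,d\tau .
\]

\begin{lem}\label{free}
We have
\begin{equation}\label{fr1}
\|\one_{|k|\ge1}\,\mu(k)\widehat g(k,tk)\|_{L^2(\R_+\times\R^d)}\lesssim\|g\|_\sigma .
\end{equation}
If $E,G\ge0$ and $\Lambda^\sigma|\Q N|\le E+G$ for $|\eta|\le3R$, then, uniformly in $R$ and $T$,
\begin{equation}\label{fr2}
\|\one_{|k|\ge R}\,\mu\,\mathcal I_RN\|_{L^2((0,T)\times\R^d)}\lesssim\|E\|_{L^1L^2}+\|G\|_{L^2_-}.
\end{equation}
\end{lem}

\begin{proof}
For $|k|\ge1$, \eqref{tr2} gives $\mu|\widehat g(k,tk)|\lesssim|k|^{1/2}(\Lambda^\sigma\Q g)^\flat(k,t|k|)$. The change of variable $z=t|k|$ proves \eqref{fr1}. In the same way,
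\[
\mu|\mathcal I_RN|\lesssim|k|^{1/2}\int_0^t\one_{\tau|k|\le2R}\,(E^\flat+G^\flat)(t-\tau,k,\tau|k|)\,d\tau .
\]
For the term with $E$, apply Minkowski's inequality in the variable $t'=t-\tau$, and then the same change of variable. For the term with $G$, Minkowski's inequality in $\tau$ bounds the $L^2_t$ norm, at fixed $k$, by
\[
|k|^{-1/2}\int_0^{2R}\|G^\flat(\cdot,k,z)\|_{L^2_t}\,dz\lesssim\|\jb\eta^{\frac12+\delta}\Lambda^{-\frac12}G(\cdot,k,\cdot)\|_{L^2_{t,\eta}}.
\]
Here we used Cauchy--Schwarz in $z$, and $\Lambda\lesssim|k|$ for $|\eta|\le3R\le3|k|$. Taking the $L^2$ norm in $k$ concludes the proof.
\end{proof}

In particular, if $(\partial_t+v\cdot\nabla_x)g\in L^1(0,T;X_\eps^\sigma)$ and $g(0)\in X_\eps^\sigma$, then Duhamel's formula, \eqref{fr1} and \eqref{tr1} show that
\begin{equation}\label{finite}
g\in C([0,T];X^\sigma_\eps),\qquad\NN_\sigma(g;[0,T])<\infty .
\end{equation}
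By \eqref{crude}, this applies to the solutions of \eqref{Wa} and to the differences considered below. All quantities that we absorb are therefore finite.

\section{Estimates for the density}\label{s5}

\subsection{Quantum Penrose stability}
Given $f$, define an operator on functions $h(t,k)$, $0\le t\le T$, by
\begin{equation}\label{defA}
\mathcal Ah(t,k)=\int_0^t\!\!\int_{|p|\le R}A(t-\tau,\tau,k,p)\,h(t-\tau,k-p)\dd p\,d\tau,
\end{equation}
where, with $\ell=k-p$,
\[
A(t,\tau,k,p)=\frac{\mu(k)}{\mu(\ell)}\,\chi(\tau|k|/R)\,w(t,\eps\ell)\,S_\eps(\tau k\cdot\ell)\,\widehat f(t,p,\tau k).
\]

\begin{prop}\label{pen}
Let $f$ solve \eqref{Wa} on $[0,T]$, with $\sup_t\|f\|_{s_0}\le M$ and $\m(f(0))\ge c>0$. For every $R\ge R_0(M,c)$ there are $K\ge R$ and $T_1>0$, depending on $M,c,R$, with the following property. If $(1+a)T\le T_1$, then for all $h\in L^2((0,T)\times\R^d)$,
\[
\frac c4\|h\|\le\|\one_{|k|\ge K}(h+\mathcal Ah)\|+\|\one_{|k|\le3K}h\| .
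\]
\end{prop}

\begin{proof}
Constants may depend on $M$. Note that $c\le1$, since $\mathcal P_w=0$ at $\xi=0$. By Minkowski's inequality in $\tau$ and then Young's inequality in $k$, an operator of the form \eqref{defA} satisfies
\begin{equation}\label{schur}
|A|\le|k|\one_{\tau|k|\le4R}\,\alpha(t,p)\quad\Longrightarrow\quad\|\mathcal A\|_{L^2\to L^2}\le4R\sup_t\|\alpha(t,\cdot)\|_{L^1(|p|\le R)} .
\end{equation}

\noindent$\bullet$ {\bf Step 1. The frozen operator.} For $q\ne0$, let $\mathcal A_q$ be the operator \eqref{defA} with kernel
\[
A_q(\tau,p)=\chi(\tau|q|/R)\,w(0,\eps q)\,S_\eps(\tau|q|^2)\,\widehat f(0,p,\tau q).
\]
After inverse Fourier transform in $k$, it acts at each $x$ as convolution in time with
\[
J(\tau,x)=\int_{|p|\le R}e^{ip\cdot x}A_q(\tau,p)\dd p .
\]
Without the two cutoffs, the Laplace transform of $J$ at $\zeta$ would be $-\mathcal P_{w(0,\cdot)}(x,\eps\zeta,\eps q;f(0))$. By \eqref{tr3}, the cutoffs change $J$ in $L^1_\tau$ by at most
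\[
C\iint_{\max(|p|,z)\ge R}z\,|\widehat f(0,p,zq/|q|)|\,dp\,dz\lesssim R^{-\delta}.
\]
For $R\ge R_0$, the Laplace transform $\widetilde J$ thus satisfies $|1+\widetilde J|\ge c/2$ on $\operatorname{Re}\zeta>0$. By the Paley--Wiener theorem, $(1+\widetilde J)^{-1}$ defines a causal operator on $L^2(\R_+)$ of norm at most $2/c$, which inverts $1+J*$. Causality allows us to restrict to $(0,T)$. Integrating in $x$, we obtain
\begin{equation}\label{frozen}
\frac c2\|h\|\le\|h+\mathcal A_qh\| .
\end{equation}

\noindent$\bullet$ {\bf Step 2. Frequency windows.} Let $\psi$ be real, smooth and supported in the unit ball, with $\|\psi\|=1$. For $R\le L\le K/4$, set $\psi_q(k)=L^{-d/2}\psi((k-q)/L)$. Then
\[
\|\psi_q(k)\|_{L^2_q}=1,\qquad\|\psi_q(k)-\psi_q(k-p)\|_{L^2_q}\lesssim|p|/L .
\]
For $|q|\ge2K$, the function $[\psi_q,\mathcal A]h$ is supported in $|k|\ge K$. There,
$|A|\lesssim R|k|\one_{\tau|k|\le2R}\|\widehat f(t,p,\cdot)\|_{L^\infty}$.
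Taking the $L^2_q$ norm under the integral and using \eqref{schur} and \eqref{GN}, we find
\begin{equation}\label{win}
\Big(\int_{|q|\ge2K}\|[\psi_q,\mathcal A]h\|^2dq\Big)^{1/2}\le\frac{C_R}L\|h\|\le\frac c8\|h\|,
\end{equation}
where the last inequality fixes $L$.

\smallskip
\noindent$\bullet$ {\bf Step 3. Comparison on a window.} Let $|q|\ge2K$. In $(\mathcal A-\mathcal A_q)\psi_qh$ we have $|\ell-q|\le L$ and $|k-q|\le2L$, and both kernels vanish unless $\tau|k|\le4R$. On this set,
\begin{gather*}
\Big|\frac{\mu(k)}{\mu(\ell)}-1\Big|+\big|\chi(\tau|k|/R)-\chi(\tau|q|/R)\big|\lesssim\frac LK,\\
|S_\eps(\tau k\cdot\ell)-S_\eps(\tau|q|^2)|\lesssim|k|\frac{RL}K,\qquad|S_\eps(\tau|q|^2)|\lesssim\frac{R|k|}{\jb{\eps q}} .
\end{gather*}
We used $|\nabla\log\mu(k)|\lesssim1/|k|$, $|S_\eps'|\le1$ and $|S_\eps(y)|\le\min(|y|,2/\eps)$. By \eqref{wc}, the quantity $|w(t,\eps\ell)-w(0,\eps q)|/\jb{\eps q}$ tends uniformly to zero with $aT+L/K$. Finally,
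\[
|\widehat f(t,p,\tau k)-\widehat f(0,p,\tau q)|\lesssim\|\widehat f(t,p,\cdot)-\widehat f(0,p,\cdot)\|_{L^\infty}+\Big(\frac{RL}K\Big)^{1/4}\|\widehat f(0,p,\cdot)\|_{C^{1/4}} .
\]
By \eqref{GN} and \eqref{lip}, the right-hand side has norm at most $C_R(T^{\kappa_0}+(L/K)^{1/4})$ in $L^1(|p|\le R)$. We now apply \eqref{schur} to $A-A_q$. For $K$ large and $T_1$ small, it gives
\begin{equation}\label{cmp}
\|(\mathcal A-\mathcal A_q)\psi_qh\|\le\frac c8\|\psi_qh\| .
\end{equation}

To conclude, write
\[
(1+\mathcal A_q)\psi_qh=\psi_q(h+\mathcal Ah)-[\psi_q,\mathcal A]h-(\mathcal A-\mathcal A_q)\psi_qh .
\]
Apply \eqref{frozen} to $\psi_qh$ and take the $L^2$ norm over $|q|\ge2K$. With \eqref{win} and \eqref{cmp}, this yields
\[
\frac c2\|\one_{|k|\ge3K}h\|\le\|\one_{|k|\ge K}(h+\mathcal Ah)\|+\frac c4\|h\|,
\]
and the proposition follows.
\end{proof}

\subsection{The stability estimate}

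\begin{prop}\label{stab}
Let $0\le\sigma\le s$, $s_1=\max(s_0,\sigma+1)$ and $I=[0,T]$, with $T\le\overline T$. Let $f\in C(I;X_\eps^s)$ be a real solution of \eqref{Wa}. Let $\tilde f\in C(I;L^2)$ be real, with
\[
\partial_t\tilde f+v\cdot\nabla_x\tilde f+B[\Phi_{\tilde f},\tilde f]=F\in L^1(I;X^\sigma_\eps).
\]
Assume that $\NN_{s_0}(f;I)+\NN_{s_1}(\tilde f;I)\le M$ and $\inf_I\m(f(t))\ge c>0$. Then
\[
\NN_\sigma(f-\tilde f;I)\le C(M,c,\overline T)\big(\|f(0)-\tilde f(0)\|_\sigma+\|F\|_{L^1(I;X_\eps^\sigma)}\big).
\]
\end{prop}

\begin{proof}
Since $(1+a)T\le\overline T+1$, it suffices to treat the case where $(1+a)T$ is small in terms of $M$ and $c$, and then to iterate. Implicit constants depend on $M$ and $c$, but not on $R,K,T$. Set
\begin{gather*}
g=f-\tilde f,\qquad W=\Lambda^\sigma\Q g,\qquad h=\mu\widehat{\rho_g},\\
\D=\|h\|_{L^2_{t,k}},\qquad e=\|g(0)\|_\sigma+\|F\|_{L^1X_\eps^\sigma},
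\end{gather*}
and let $Y$ be as in Proposition \ref{smooth}. The difference solves
\[
(\partial_t+v\cdot\nabla_x)g=N:=-F-B[\Phi_{\tilde f},g]-B[\Phi_g,g]-B[\Phi_g,\tilde f].
\]
By \eqref{crude}, $N\in L^1X_\eps^\sigma$, so \eqref{finite} holds.

\smallskip
\noindent$\bullet$ {\bf Step 1. Smoothing.} We have $|k\cdot\nabla_\eta\Lambda^\sigma|\le\sigma\Lambda^\sigma$. By \eqref{pw}, $W$ solves \eqref{eqW} with $\Phi=\Phi_{\tilde f}+\Phi_g=\Phi_f$ and
\begin{align*}
E&=C\big(|W|+\Lambda^\sigma|\Q F|+(\K_1+\K_3)[\Phi_{\tilde f},g]+\K_1[\Phi_g,g]+\K_2[\Phi_g,\tilde f]\big),\\
G&=C\big(\K_3[\Phi_g,g]+\K_3[\Phi_g,\tilde f]\big).
\end{align*}
Since $\NN_{s_0}(g;I)\le M$, \eqref{Kj} and Cauchy--Schwarz in time give
\[
\beta\lesssim T^{1/2},\qquad\|E\|_{L^1L^2}\lesssim e+T^{1/2}(Y+\D),\qquad\|\jb\eta^\delta G\|_{L^2_-}\lesssim\D .
\]
For small $T$, \eqref{sm1} implies
\begin{equation}\label{YD}
Y\lesssim e+\D .
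\end{equation}
Let $\mathcal J^2$ be the left-hand side of \eqref{sm2}. Then $\mathcal J^2\lesssim e^2+e\D+(T^{1/2}+R^{-\delta})\D^2$, and so
\begin{equation}\label{J}
\mathcal J\lesssim R^{\delta/2}e+(T^{1/4}+R^{-\delta/2})\D .
\end{equation}

\noindent$\bullet$ {\bf Step 2. The equation for the density.} For almost every $k$, Duhamel's formula holds in $H^r_\eta$, hence pointwise in $\eta$. It shows that $\tau\mapsto\widehat g(t-\tau,k,\tau k)$ has derivative $-\widehat N(t-\tau,k,\tau k)$. Multiplying by $\chi(\tau|k|/R)$ and integrating by parts, we get
\begin{equation}\label{rho}
\widehat{\rho_g}(t,k)=\chi\Big(\frac{t|k|}R\Big)\widehat g(0,k,tk)+\mathcal I_RN(t,k)-\frac{|k|}R\int_0^t\chi'\Big(\frac{\tau|k|}R\Big)\widehat g(t-\tau,k,\tau k)\,d\tau .
\end{equation}
We multiply by $\mu\one_{|k|\ge R}$ and estimate in $L^2_{t,k}$. The first term is $O(e)$ by \eqref{fr1}. By \eqref{tr2}, the $L^2_t$ norm of the last term is at most
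\[
\frac{C|k|^{1/2}}R\int_R^{2R}\|W^\flat(\cdot,k,z)\|_{L^2_t}\,dz\lesssim\Big(\frac{|k|}R\int_R^{2R}\|W^\flat(\cdot,k,z)\|^2_{L^2_t}\,dz\Big)^{1/2}.
\]
This term is therefore $O(\mathcal J)$.

For the middle term, write $u_\le=\one_{|D_x|\le R}u$ and $u_>=u-u_\le$. Then $N=N'-B[\Phi_g,f_\le]$, where
\[
N'=-F-B[\Phi_{\tilde f},g]-B[\Phi_g,g_>]-B[\Phi_g,\tilde f_>].
\]
By the definition of $\mathcal A$, we have $\mu\,\mathcal I_RB[\Phi_g,f_\le]=\mathcal Ah$. By \eqref{pw}, $\Lambda^\sigma|\Q N'|\lesssim E'+G'$ for $|\eta|\le3R$, with
\[
E'=E+\one_{|\eta|\le3R}\big(|\mathcal B_{\Phi_{\tilde f}}W|+|\mathcal B_{\Phi_g}\one_{|k|>R}W|\big),\qquad G'=\K_3[\Phi_g,g_>]+\K_3[\Phi_g,\tilde f_>].
\]
The operator $\one_{|\eta|\le3R}\mathcal B_\Psi$ has norm at most $CR|\Psi|_{s_0}$ on $L^2$. Moreover $\|u_>\|_{s_0-\delta}\le R^{-\delta}\|u\|_{s_0}$. Hence
\[
\|E'\|_{L^1L^2}\lesssim e+RT^{1/2}(Y+\D),\qquad\|G'\|_{L^2_-}\lesssim R^{-\delta}\D .
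\]
Using \eqref{fr2}, \eqref{YD} and \eqref{J} in \eqref{rho}, we arrive at
\[
\|\one_{|k|\ge R}(h+\mathcal Ah)\|\lesssim C_Re+(R^{-\delta/2}+RT^{1/4})\D .
\]

\noindent$\bullet$ {\bf Step 3. Conclusion.} By \eqref{tr1}, $\|\one_{|k|\le3K}h\|\lesssim(KT)^{1/2}Y$. Proposition \ref{pen} now gives
\[
\D\le C_{R,K}\,e+C\big(R^{-\delta/2}+RT^{1/4}+(KT)^{1/2}\big)\D .
\]
Choose $R\ge R_0$ with $CR^{-\delta/2}\le1/4$. This determines $K$ and $T_1$. For $(1+a)T$ small enough we obtain $\D\le2C_{R,K}e$, and \eqref{YD} ends the proof.
\end{proof}

\section{End of the proof}\label{s6}

\subsection{The bootstrap argument}

\begin{lem}\label{boot}
Let $A,c>0$ and $0<T\le\overline T$. Let $f$ be the maximal real solution of \eqref{Wa}, with $\|f(0)\|_s\le M_0$ and $\m(f(0))>c$. Let $T_\eps$ be the supremum of the times $t\le T$ in its lifespan such that
\begin{equation}\label{bs}
\|\rho_f\|_{L^2(0,t;H_\eps^{s_0+1/2})}\le A,\qquad\inf_{[0,t]}\m(f)\ge c .
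\end{equation}
Then $f$ exists on $[0,T_\eps]$, and
\begin{equation}\label{tame}
\NN_s(f;[0,T_\eps])\le C(A,c,M_0,\overline T)\,\|f(0)\|_s .
\end{equation}
If $T_\eps<T$, one of the inequalities \eqref{bs} is an equality at $t=T_\eps$.
\end{lem}

\begin{proof}
Both quantities in \eqref{bs} are continuous in $t$, by \eqref{finite} and Lemma \ref{margin}. Let $t<T_\eps$. By Lemma \ref{bil} with $\sigma=s_0$, $W=\Lambda^{s_0}\Q f$ solves \eqref{eqW} with $\Phi=\Phi_f$, $E=C(|W|+\K_1[\Phi_f,f])$ and $G=C\K_3[\Phi_f,f]$.

Cut $[0,t]$ into intervals $I_j=[t_j,t_{j+1}]$ such that $|I_j|+\|\rho_f\|_{L^2(I_j;H_\eps^{s_0+1/2})}\le\kappa$. Their number can be bounded in terms of $\kappa,A,\overline T$. On $I_j$, \eqref{sm1} and \eqref{Kj} give $Y\lesssim\|W(t_j)\|+\kappa Y$. For a fixed small $\kappa$, we deduce that
\[
\sup_{[0,t]}\|f\|_{s_0}\le C(A,\overline T)M_0.
\]
Proposition \ref{stab} with $\tilde f=0$ and $\sigma=s$ then gives the bound \eqref{tame} on $[0,t]$. This bound does not depend on $t$, so $f$ continues up to $T_\eps$, and beyond it if $T_\eps<T$. The last claim follows by continuity.
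\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
We prove it for \eqref{Wa}. Apply Lemma \ref{boot} with $A=1$, $c=c_0/2$ and $\overline T=1$. By \eqref{tame} and \eqref{tr1}, the density is $O(T^{1/2})$ in $L^2(0,T_\eps;H^0_\eps)$ and $O(1)$ in $L^2(0,T_\eps;H_\eps^{s+1/2})$. By interpolation, the first inequality in \eqref{bs} is strict for small $T$. So is the second, by \eqref{lip} and Lemma \ref{margin}. Hence $T_\eps=T$ whenever $T\le T_0(M_0,c_0)$. We record that $\m(f_\eps(t))\ge c_0/2$ on $[0,T]$, and that $T_0$ does not depend on $a$.
\end{proof}

\subsection{The limit equation}

\begin{lem}[Compactness]\label{cpt}
Let $\eps_n\to0$ and $T_n\to T$. Let $f_n$ be real solutions of \eqref{Wa} with $\eps=\eps_n$, such that $\NN_s(f_n;[0,T_n])\le M$ and $f_n(0)\to f^0$ in $L^2$. Extend $f_n$ by $f_n(T_n)$ after $T_n$. Then a subsequence converges in $C([0,T];L^2)$ to a regular solution $f$ of the limit equation, and $\sup_t\|f\|_{\HH^s_{2r}}\lesssim M$.
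\end{lem}

\begin{proof}
By \eqref{lip} and Ascoli's theorem, a subsequence converges to some $f$ in $C([0,T];L^2_{\rm loc})$, and weakly in $\HH^s_r$ at each time. Then $P_+^\alpha P_-^\beta f_n\to v^{\alpha+\beta}f$ in distributions, and $\rho_{f_n}\rightharpoonup\rho_f$ in $H^s$. Lower semicontinuity gives the bounds on $f$ and $\rho_f$.

The function
\[
\jb\ell^{-3/2}\jb\eta^{-3/2}\big(w(t,\eps\ell)S_\eps(\ell\cdot\eta)-w(t,0)\,\ell\cdot\eta\big)
\]
tends uniformly to zero with $\eps$. Since $s-\frac32>\frac d2$, \eqref{young} shows that
\[
B_{\eps_n}[\Phi_{f_n},f_n]+w(t,0)\nabla_v\cdot(f_n\nabla_x\rho_{f_n})\longrightarrow0\quad\text{in }L^2,
\]
uniformly in time. By weak-strong convergence in the product, $f$ solves the limit equation.

We have $\nabla_x\rho_f\in L^\infty$ and $f\in L^\infty\HH^1_1$, so $\|f(t)\|=\|f^0\|=\lim\|f_n(t)\|$. The convergence is thus strong in $L^2$ at each time. It is uniform in time by \eqref{lip}.
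\end{proof}

\begin{lem}[Consistency]\label{cons}
Let $f$ be a regular solution of the limit equation on $I=[0,T]$, and let $\tilde f=\Pi_\eps f$. Then $\NN_s(\tilde f;I)$ is bounded uniformly in $\eps$. The residual $F$, defined as in Proposition \ref{stab}, tends to zero in $L^1(I;X_\eps^{s-1})$. Under \eqref{theta}, it is $O(\eps^\theta)$ in $L^1(I;X_\eps^{s-1-\theta})$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{comp}. We have $\widehat F(k,\eta)=\int n\,\widehat{\rho_f}(\ell)\widehat f(p,\eta)\dd\ell$, where $p=k-\ell$ and
\[
n=\one_{\eps|\ell|\le1}\one_{\eps|p|\le1}\,w(t,\eps\ell)S_\eps(\ell\cdot\eta)-\one_{\eps|k|\le1}\,w(t,0)\,\ell\cdot\eta .
\]
Since $\widehat F$ is supported in $\eps|k|\le2$, \eqref{comp} allows us to estimate $F$ in $\HH^{s-1-\theta}_{2r}$. Let $\theta$ be as in \eqref{theta}, or $\theta=0$. For $\eps|\ell|\le1$ and $|\alpha|\le2r$, Taylor's formula gives
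\[
|\partial_\eta^\alpha(S_\eps(\ell\cdot\eta)-\ell\cdot\eta)|\lesssim|\ell|\jb\eta\min(1,\eps|\ell|\jb\eta)^2 .
\]
If $\eps(|\ell|+|p|)\le1$, all the cutoffs equal $1$, and $|\partial^\alpha_\eta n|\lesssim|\ell|\jb\eta(\eps|\ell|\jb\eta)^\theta$. Otherwise,
$|\partial_\eta^\alpha n|\lesssim|\ell|\jb\eta\le|\ell|\jb\eta\,\eps^\theta(|\ell|+|p|)^\theta$.
In both cases $|\partial_\eta^\alpha n|\lesssim\eps^\theta(\jb\ell\Lambda')^{1+\theta}$. Therefore
\[
\Lambda^{s-1-\theta}|\partial_\eta^\alpha n|\lesssim\eps^\theta\jb\ell^{s+\frac12}\Lambda'^s\min(\jb\ell,\Lambda')^{-(s-\frac12-\theta)}.
\]
As $s-\frac12-\theta>\frac d2$, the Leibniz rule and \eqref{young} yield
\[
\|F\|_{s-1-\theta}\lesssim\eps^\theta\|\rho_f\|_{H^{s+1/2}}\|f\|_{\HH^s_{2r}},
\]
which we integrate in time. For $\theta=0$, we have $\partial_\eta^\alpha n\to0$ pointwise, and dominated convergence applies.
\end{proof}

\begin{lem}[Uniqueness]\label{uniq}
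A regular and stable solution $f$ of the limit equation on $[0,T]$ coincides with every regular solution $f'$ having the same datum.
\end{lem}

\begin{proof}
Suppose that they agree up to a time $t_0<T$. By \eqref{comp} and Lemma \ref{margin}, the data $\Pi_\eps f(t_0)$ satisfy {\bf A1} and {\bf A2} for small $\eps$. Part (i) gives solutions $f_\eps$, uniformly bounded and stable on a fixed interval starting at $t_0$. Apply Proposition \ref{stab} with $\sigma=s-1$, first with $\tilde f=\Pi_\eps f$ and then with $\tilde f=\Pi_\eps f'$. By Lemma \ref{cons}, $f_\eps$ converges in $L^2$ to both $f$ and $f'$. So they agree beyond $t_0$, and by continuity on $[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{main} (ii) and (iii)}
Part (i) and Lemmas \ref{cpt} and \ref{margin} give a regular and stable solution on a short interval. Lemma \ref{uniq} then defines the maximal one, $f$, on $[0,T^*)$.

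\smallskip
\noindent$\bullet$ {\bf Uniform bounds on $[0,T]$.} Fix $T<T^*$. For small $\eps$, apply Lemma \ref{boot} to $f_\eps$ with
\[
A=1+\|\rho_f\|_{L^2(0,T;H^{s_0+1/2})},\qquad c=\frac12\inf_{[0,T]}\m(f).
\]
Every sequence $\eps_n\to0$ has a subsequence along which $T_{\eps_n}$ converges and Lemma \ref{cpt} applies. By Lemma \ref{uniq} the limit is $f$. Together with \eqref{lip}, this shows that
\begin{equation}\label{L2}
\sup_{[0,T_\eps]}\|f_\eps-f\|\longrightarrow0 .
\end{equation}
By Lemma \ref{margin}, the second inequality in \eqref{bs} is strict at $T_\eps$ for small $\eps$.

By \eqref{GN}, the densities also converge in $L^2_x$, uniformly on $[0,T_\eps]$. By \eqref{tame}, the frequencies $|k|\ge K$ contribute at most $CK^{s_0-s}$ to the first norm in \eqref{bs}. On $|k|\le K$ we have $\jb{\eps k}\to1$ uniformly. Letting $\eps\to0$ and then $K\to\infty$, we get
\[
\limsup_{\eps\to0}\|\rho_{f_\eps}\|_{L^2(0,T_\eps;H_\eps^{s_0+1/2})}\le A-1 .
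\]
Hence $T_\eps=T$ for small $\eps$, and \eqref{tame} is the required bound.

\smallskip
\noindent$\bullet$ {\bf Convergence.} The function $\Pi_\eps(f_\eps-f)$ is bounded in $\HH^s_{2r}$ by \eqref{comp}. By \eqref{L2} and interpolation, it tends to zero in $\HH^{s'}_r$, uniformly in time. The remainder $(1-\Pi_\eps)(f_\eps-f)$ is $O(\eps^{s-s'})$ in this space. The densities converge in $L^2H^{s'+1/2}$ by interpolation. This proves \eqref{conv}.

\smallskip
\noindent$\bullet$ {\bf Continuation.} Suppose that $T^*<\infty$ and that \eqref{blow} fails. We may choose $s_0$ so that $\rho_f\in L^2(0,T^*;H^{s_0+1/2})$. Then $A$ and $1/c$ above stay bounded as $T\to T^*$. By \eqref{tame} and Lemma \ref{cpt}, $f$ is bounded in $\HH_{2r}^s$ on $[0,T^*)$. Part (i) and Lemma \ref{cpt}, applied to the data $\Pi_\eps f(t_0)$, extend $f$ as a regular and stable solution for a time independent of $t_0<T^*$. This contradicts maximality.

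\smallskip
\noindent$\bullet$ {\bf Rate.} Apply Proposition \ref{stab} to $f_\eps$ and $\tilde f=\Pi_\eps f$, with $\sigma=s-1-\theta$. Here $\sigma\ge0$ and $s_1\le s$. By Lemma \ref{cons},
\[
\NN_\sigma(f_\eps-\Pi_\eps f;[0,T])\le C_T\big(\eps^\theta+\|f^0_\eps-\Pi_\eps f^0\|_\sigma\big).
\]
By {\bf A1} and \eqref{comp}, the last norm is at most $\eps^{1+\theta}M_0+C\|\Pi_\eps(f_\eps^0-f^0)\|_{\HH^\sigma_{2r}}$. Finally, $(1-\Pi_\eps)f$ and its density are $O(\eps^{1+\theta})$ in the norms of \eqref{rate}. This proves \eqref{rate}.\qed

\subsection{Proof of Theorem \ref{global}}\label{s6g}
We first solve \eqref{Wa} on the whole interval $[0,1/a]$, with data $g_\eps^0$. In case (b), the proof of part (i) applies as soon as $1/a\le T_0(M_0,c_0)$. In case (a), we use Lemma \ref{boot} with $A=1$, $c=1/2$ and $T=1$. For small $M_0$, it gives $\NN_s(g_\eps;[0,T_\eps])\le CM_0$, with $C$ independent of $M_0\le1$. By Lemma \ref{margin}, both inequalities in \eqref{bs} are then strict, so $T_\eps=1$.

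In both cases, $g_\eps$ is uniformly bounded and stable on $[0,1/a]$. If the data converge, Lemmas \ref{cpt}, \ref{margin} and \ref{uniq} show that $g_\eps$ converges in $C([0,1/a];L^2)$ to a regular and stable solution $g$ of the limit equation. The proofs of \eqref{conv} and \eqref{rate} then apply to $g_\eps-g$ on this closed interval.

For $t\ge0$, set
\[
\lambda=\frac1{1+at},\qquad\tau=\lambda t,\qquad y=\lambda x,\qquad u=\frac v\lambda-ax,\qquad f_\eps(t,x,v)=g_\eps(\tau,y,u).
\]
Then $\lambda=1-a\tau$, $f_\eps(0)=f^0_\eps$, and
\[
\partial_t+v\cdot\nabla_x=\lambda^2(\partial_\tau+u\cdot\nabla_y),\qquad\rho_{f_\eps}(t,x)=\lambda^d\rho_{g_\eps}(\tau,y),\qquad\lambda\big(x\pm\tfrac\eps2D_v\big)=y\pm\tfrac\eps2D_u .
\]
In particular,
\[
\big(\widehat V(\eps D)\rho_{f_\eps}\big)(t,x)=\lambda^2\big(w_\lambda(\eps D)\rho_{g_\eps}\big)(\tau,y).
\]
By \eqref{B}, $f_\eps$ solves \eqref{W} on $[0,+\infty)$. The same transformation turns $g$ into a global solution $f$ of \eqref{V}. If $f_\eps^0$ also lies in $X^s_\eps$, then $f_\eps$ is the maximal solution of Section \ref{s3}. Indeed, the linear equation with the potential of $f_\eps$ is well posed both in $L^2$ and, by \eqref{crude}, in $X_\eps^s$.

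Since $\lambda(x+tv)=x+\tau(v-ax)$, the profiles are related by
\[
f_\eps^\#(t,x,v)=g_\eps^\#(\tau,x,v-ax),
\]
and likewise for $f$ and $g$. The value $t=+\infty$ corresponds to $\tau=1/a$. The linear changes of variables involved are bounded on every $H^\sigma$, uniformly for $\tau\in[0,1/a]$. The continuity, the $H^s$ bound and both convergence statements thus follow from those for $g_\eps$.

The decay of the density follows from $\|\rho_{g_\eps}\|_{L^\infty}\lesssim\|g_\eps\|_s$. Finally, \eqref{lip} gives $\|\partial_\tau g_\eps^\#\|\le C(1-a\tau)^{d-2}$. Integrating from $\tau$ to $1/a$ yields the last bound in \eqref{decay}. The same estimates hold for $g$.\qed

\end{document}
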